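\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\E}{\mathcal{E}}

\begin{document}
\title[Inviscid Damping despite Echo Chains]{Inviscid Damping despite Echo Chains:
Global Bounds, Bounded Vorticity and Sharp Time Scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global-in-time form of nonlinear inviscid damping near Couette flow in a
periodic channel which requires no regularity. For every solution of the Euler
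equations whose vorticity perturbation is bounded by $\epsilon$, the long-time
average of the energy of the non-shear part of the velocity is at most $C\epsilon$
times the enstrophy of the perturbation. The factor $\epsilon$ is optimal. The
estimate is uniform in the viscosity $\nu$ and yields the sharp time scale
$\nu^{-1/3}+\epsilon^2/\nu$ of enhanced dissipation for all amplitudes
$\epsilon\le 1$. Moreover, we show that the stability threshold $\nu^{1/3}$ holds
in $L^\infty$, without any derivatives. The main tool is an estimate for integrals
along particle paths which remains valid when particles are trapped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

The subject of this article is the long-time behavior of a two-dimensional fluid
close to Couette flow $(y,0)$. The perturbation $\omega$ of the vorticity solves
\begin{align}
\label{eq:main}
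\dt\omega+y\p_x\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad
u=\nabla^\perp\Delta^{-1}\omega,\qquad \omega|_{t=0}=\omega_0,
\end{align}
with $\nu\geq 0$ on $D=\T\times\R$. If $\nu=0$ we also allow the finite channel
$D=\T\times[0,1]$ with impermeable walls. In the linearized Euler equations the
vorticity is sheared to ever finer scales and the non-shear part $u_{\neq}$ of the
velocity tends to zero \cite{Orr}. This is called inviscid damping. In the
nonlinear problem mixed vorticity can be partly unmixed again, and such echoes can
trigger one another. The following works describe the state of the problem:
\begin{itemize}
\item Bedrossian and Masmoudi \cite{BM} proved nonlinear inviscid damping for small
perturbations which are smoother than Gevrey $2$. For finite channels and other
monotone shear flows see \cite{IJ1,IJ2,MZ3,HIZ}.
\item Below Gevrey $2$, Deng and Masmoudi \cite{DM} showed that chains of echoes
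cause norm inflation of the vorticity. Deng and Zillinger \cite{DZ} followed
complete chains in a linear model. They found solutions whose vorticity diverges
while their velocity converges.
\item There are non-shear steady states and traveling waves which are arbitrarily
small in $H^s$, $s<3/2$ \cite{LZ,CL}. Hence the velocity does not converge to a
shear flow for all small bounded vorticities.
\item For data of size $\epsilon$ in $H^s$, $s>2$, Guo and Luo \cite{GL1} proved
damping up to times of order $\epsilon^{-1/2}$. In \cite{GL2} they obtained global
damping for small nonnegative bounded vorticity in domains which are not periodic,
where the vorticity can spread out in space.
\item For $\nu>0$ one asks how small $\omega_0$ has to be for $\omega_{\neq}$ to
decay on the linear time scale $\nu^{-1/3}$. For Gevrey data the size is
independent of $\nu$ \cite{BMV}. The size $\nu^{1/2}$ suffices in $H^s$, $s>1$
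\cite{BVW}, and in $H^{\log}_xL^2_y$ \cite{MZ1}, where the exponent is sharp
\cite{LMZ}. The size $\nu^{1/3}$ was reached by Masmoudi and Zhao \cite{MZ2} in
high Sobolev regularity and by Wei and Zhang \cite{WZ} for velocities in $H^3$.
In both works derivatives are spent to control echoes.
\end{itemize}
Our approach is guided by two observations:
\begin{enumerate}
\item The global results for the Euler equations in periodic geometry deduce damping
from regularity of the vorticity in a moving frame, which is exactly what echo
chains destroy. It is suggested in \cite{DZ} that the velocity is more robust and
that conservation laws may limit the effect of echoes; see also the open questions
in \cite{GL1}. We know of no earlier estimate which shows any damping for all times
and all small data in a class below Gevrey $2$.
\item If the vorticity has size $\epsilon$, a resonance at time $t$ amplifies by a
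factor of at most about $\epsilon t$. Thus echoes should be perturbative on
\emph{any} time interval of length $c/\epsilon$. Furthermore, the linearized problem
satisfies $\int\|u_{\neq}\|_{L^2}^2dt\lesssim\|\omega_0\|_{L^2}^2$, which involves no
derivatives. If this bound can be proved in the nonlinear problem on such an
interval using only \emph{conserved} norms, it can be restarted indefinitely.
\end{enumerate}
The difficulty lies in reaching the time $1/\epsilon$. Suppose that
$\|u_{\neq}\|_{L^2_tL^2}\lesssim\epsilon$. By the Cauchy--Schwarz inequality a
typical particle changes its height by at most $\epsilon t^{1/2}$, so its horizontal
position is known up to $\epsilon t^{3/2}$. This is useful only until
$t\sim\epsilon^{-2/3}$, which corresponds to the threshold $\nu^{1/2}$. To go further
one has to use that the velocity oscillates along the particle path. However, this
path is unknown, and resonant particles may become trapped \cite{ON}. We resolve this
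in Proposition \ref{prop:paths} and obtain the following result, in which $U$ is the
average in $x$ of the horizontal component of $u$.

\begin{thm}[Global damping]
\label{thm:euler}
There is an absolute constant $C$ with the following property. Let $\nu=0$, let
$\omega_0\in L^1\cap L^\infty$ and $\|\omega_0\|_{L^\infty}\le\epsilon$. Then for all
$0\le t_0<t_1$,
\begin{align}
\label{eq:euler}
\int_{t_0}^{t_1}\big\||\p_x|^{1/2}u_{\neq}(t)\big\|_{L^2}^2\,dt
\le C\big(1+\epsilon(t_1-t_0)\big)\|\omega_0\|_{L^2}^2 .
\end{align}
In particular,
\begin{align*}
\limsup_{t\to\infty}\frac1t\int_0^t\|u_{\neq}(s)\|_{L^2}^2\,ds
\le C\|\omega_0\|_{L^\infty}\|\omega_0\|_{L^2}^2 .
\end{align*}
If $D=\T\times[0,1]$ and $Y_t(x,y)$ is the height at time $t$ of the particle starting
at $(x,y)$, then in addition for all $t>0$,
\begin{align}
\label{eq:height}
\|Y_t-y\|_{L^1}&\le C(\epsilon+\epsilon^2t),\\
\label{eq:frozen}
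\frac1t\int_0^t\|u(s)-(U(0),0)\|_{L^2}^2\,ds
&\le C\epsilon^2\Big(\frac1t+\epsilon+\epsilon^2t\Big).
\end{align}
\end{thm}

Thus, in the finite channel a velocity perturbation of size $\epsilon$ is, in mean
square, within $C\epsilon^{3/2}$ of a shear flow on every time interval of length
$1/\epsilon$, however many echo chains have occurred before. For
$1\ll t\ll\epsilon^{-2}$ it is, in the same sense, within $o(\epsilon)$ of the shear
flow predicted by the linear theory. No condition on the support is needed, and the
mean flow may be spectrally unstable.

Our proof is uniform in the viscosity and applies on both sides of the stability
threshold.

\begin{thm}[Enhanced dissipation]
\label{thm:ns}
There are absolute constants $c,C>0$ with the following property. Let $0<\nu\le1$,
$D=\T\times\R$, $\omega_0\in L^1\cap L^\infty$ and
$\|\omega_0\|_{L^\infty}\le\epsilon$. Then for all $t>0$,
\begin{align}
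\label{eq:ns1}
\int_0^t\big\||\p_x|^{1/2}u_{\neq}(s)\big\|_{L^2}^2\,ds
&\le C\Big(1+\min\Big(\epsilon t,\frac{\epsilon^3}{\nu}\Big)\Big)\|\omega_0\|_{L^2}^2,\\
\label{eq:ns2}
\int_0^\infty\|\omega_{\neq}(s)\|_{L^2}^2\,ds
&\le C\Big(\nu^{-1/3}+\frac{\epsilon^2}{\nu}\Big)\|\omega_0\|_{L^2}^2 .
\end{align}
If $\epsilon\le c\nu^{1/3}$, then furthermore
\begin{align}
\label{eq:ns3}
\|\omega_{\neq}(t)\|_{L^2}\le 4e^{-c\nu^{1/3}t}\|\omega_0\|_{L^2}.
\end{align}
\end{thm}

The terms $1$ and $\nu^{-1/3}$ in these bounds are those of the linearized problem.
The other terms are attained by a single trapped vortex.

\begin{thm}[Optimality]
\label{thm:sharp}
There is an absolute constant $c>0$ such that for every $0<\epsilon\le1$ there is
$\omega_0\in C_c^\infty(\T\times\R)$ with $\|\omega_0\|_{L^\infty}=\epsilon$ for which
\begin{align*}
\|u_{\neq}(t)\|_{L^2}^2\ge c\epsilon\|\omega_0\|_{L^2}^2,\qquad
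\|\omega_{\neq}(t)\|_{L^2}\ge c\|\omega_0\|_{L^2}
\end{align*}
whenever $0\le\nu\le1$, $t\geq0$ and $\nu t\le c\epsilon^2$. These data satisfy
$\|\omega_0\|_{L^p}\le C\epsilon^{1+1/p}$ and
$\|\omega_0\|_{H^s}\le C_s\epsilon^{3/2-s}$ for $1\le p\le\infty$ and $s\ge0$.
\end{thm}

In particular, exponential decay as in \eqref{eq:ns3} with uniform constants fails as
$\epsilon\nu^{-1/3}\to\infty$. It also fails if the smallness condition
$c\nu^{1/3}$ is imposed only in $L^p$, $p<\infty$, or only in $H^s$, $s<1/2$.

We do not decide whether the velocity converges exactly for all small data in $H^s$
with $s$ large. Theorem \ref{thm:euler} bounds the extent to which this can fail, and
in the class of bounded vorticities that bound is the best possible.

The sections are arranged as follows:
\begin{itemize}
\item Section \ref{sec:wp} collects the conservation laws and shows that the mean flow
varies slowly.
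\item Section \ref{sec:paths} contains the main estimate. It concerns arbitrary
incompressible perturbations of a shear flow and does not use equation
\eqref{eq:main}.
\item In Section \ref{sec:transport} we translate this estimate into bounds for
transported quantities. Viscosity enters as a random rigid translation.
\item In Section \ref{sec:full} we prove the three theorems, and in Section
\ref{sec:discussion} we comment on their scope.
\end{itemize}

\subsubsection{Notation}
\label{sec:notation}
\begin{itemize}
\item We write $D=\T\times I$ with $\T=\R/2\pi\Z$. The norm of $L^p(D)$ is
$\|\cdot\|_p$ and the inner product of $L^2(D)$ is $(\cdot,\cdot)$. For a time interval
$J$ we set $\|g\|_J=\|g\|_{L^2(J\times D)}$. If $I=\R$, then $H^1_0(D)=H^1(D)$.
\item The Fourier coefficients in $x$ are $\hat f_k(y)$. We write
$\langle f\rangle=\hat f_0$ and $f_{\neq}=f-\langle f\rangle$. The letter $K$ ranges over
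$1,2,4,\dots$ and $f_K$ is the projection of $f$ onto the modes $K\le|k|<2K$.
\item We have $u=(U(t,y),0)+u_{\neq}$. Here
$u_{\neq}=\nabla^\perp\psi=(-\p_y\psi,\p_x\psi)$ with $\Delta\psi=\omega_{\neq}$ and
$\psi\in H^1_0(D)$. The mean flow satisfies $\p_yU=-\langle\omega\rangle$ and is
normalized by $U(t,\infty)+U(t,-\infty)=0$ or by $\int_0^1U\,dy=0$.
\item For a vector field $w=(w^x,w^y)$ we define
\begin{align*}
\E_w(J)=\sum_KK\|w_K\|_J^2,\qquad \E(J)=\E_u(J).
\end{align*}
This quantity is additive in $J$ and agrees with
$\||\p_x|^{1/2}w_{\neq}\|_J^2$ up to a factor $2$.
\item We write $a\lesssim b$ if $a\le Cb$ with an absolute constant $C$.
\end{itemize}

\section{Wellposedness and the Mean Flow}
\label{sec:wp}

Equation \eqref{eq:main} has a unique global solution for
$\omega_0\in L^1\cap L^\infty$, by Yudovich's theory \cite{Yu} and its viscous
counterpart. We can approximate $\omega_0$ in $L^1\cap L^2$ by functions in
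$C_c^\infty$ which are bounded by $\epsilon$. The solutions then converge weakly at
each time, and for $\nu=0$ the particle paths converge as well. All bounds in Theorems
\ref{thm:euler} and \ref{thm:ns} pass to this limit. Hence we assume from now on that
$\omega_0\in C_c^\infty$, so that the solution is smooth and, if $I=\R$, rapidly
decaying in $y$.

Let $f$ solve
\begin{align}
\label{eq:scalar}
\dt f+y\p_xf+u\cdot\nabla f=\nu\Delta f
\end{align}
on $J=[t_0,t_1]$, for example $f=\omega$. Then all norms $\|f(t)\|_p$ are
non-increasing and
\begin{align}
\label{eq:energy}
2\nu\|\nabla f\|_J^2\le\|f(t_0)\|_2^2 .
\end{align}
Since $\|u_K\|_2^2=-(\omega,\psi_K)\le K^{-1}\|\omega_K\|_2\|u_K\|_2$, we also have the
rough bound
\begin{align}
\label{eq:rough}
\E(J)\le\|\omega_{\neq}\|_J^2\le|J|\,\|\omega_0\|_2^2 .
\end{align}

\begin{defi}
A number $T\ge1$ is \emph{admissible} if $\epsilon T\le\frac14$ and $\nu T^3\le1$.
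\end{defi}

\begin{lem}[Slow mean flow]
\label{lem:mean}
If $T$ is admissible, then $|\p_yU|\le\epsilon\le\frac14$ and
\begin{align*}
|U(t,y)-U(s,y)|\le T^{-4/3}|t-s|^{1/3}\qquad\text{for }|t-s|\le T.
\end{align*}
\end{lem}

\begin{proof}
The first bound holds because $\p_yU=-\langle\omega\rangle$. Averaging the equation in
$x$ gives
\begin{align}
\label{eq:U}
\dt U=\nu\p_y^2U+\langle u^y\omega\rangle .
\end{align}
In both domains the Green's function of $k^2-\p_y^2$ lies between $0$ and
$e^{-|k||y-y'|}/(2|k|)$. Hence
$|k\hat\psi_k(y)|\le\frac12\int e^{-|y-y'|}|\hat\omega_k(y')|\,dy'$, and Minkowski's
inequality gives $\langle|u^y|^2\rangle^{1/2}\le\epsilon$. Thus
$|\langle u^y\omega\rangle|\le\epsilon^2$. By Duhamel's formula,
\begin{align*}
|U(t,y)-U(s,y)|\le\epsilon\sqrt{2\nu|t-s|}+\epsilon^2|t-s|
\le\frac1T\Big(\frac{|t-s|}{T}\Big)^{1/3}.
\end{align*}
\end{proof}

\section{Resonances, Paths and Displacements}
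\label{sec:paths}

In this section we fix $T\ge1$, $\Lambda\ge1$ and a time interval $J_0$ with
$|J_0|\le T$. All intervals $J$ are contained in $J_0$. We are given a shear profile
$b(t,y)$ with
\begin{align}
\label{eq:b}
\tfrac12\le\p_yb\le\tfrac32,\qquad
|b(t,y)-b(s,y)|\le\Lambda T^{-4/3}|t-s|^{1/3},
\end{align}
and a field $w=\nabla^\perp\phi$ with $\phi(t)\in H^1_0(D)$, $\langle\phi\rangle=0$ and
$\E_w(J_0)<\infty$. We assume that $b$ and $w$ are continuous in time and smooth in
space and that $w$ and $\nabla w$ are bounded. No smallness of $w$ is assumed.

Let $\Theta_{s,t}$ be the flow of $(b,0)$ from time $s$ to time $t$, and let
$\Phi_{s,t}$ be the flow of $(b,0)+w$. Both preserve Lebesgue measure on $D$. Our aim
is to compare integrals along these two families of paths.

\begin{defi}
A function $g\in L^2(J;H^1_0(D))$ is \emph{$K$-localized} if $g=g_K$. For $J=[s,t]$ we
define two functions of the starting point $z\in D$ by
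\begin{align*}
L_Jg(z)&=\int_Jg(r,\Theta_{s,r}(z))\,dr,\\
R_Jg(z)&=\int_Jg(r,\Phi_{s,r}(z))\,dr-L_Jg(z).
\end{align*}
For $\tau>0$ we use the truncated distance and the norm
\begin{align*}
d_\tau\big((x,y),(x',y')\big)&=\min\big(1,\operatorname{dist}_\T(x,x')+\tau|y-y'|\big),\\
\|h\|_{1,\tau}&=\|h\|_2+\|\p_xh\|_2+\tau^{-1}\|\p_yh\|_2 .
\end{align*}
\end{defi}

These are related by a standard inequality, which we recall in Appendix
\ref{sec:appendix}: if $\Phi,\Theta$ are measure-preserving maps of $D$ and
$h\in H^1_0(D)$, then
\begin{align}
\label{eq:comp}
\|h\circ\Phi-h\circ\Theta\|_1\lesssim\|h\|_{1,\tau}\,\|d_\tau(\Phi,\Theta)\|_2 .
\end{align}

\subsection{The Shear Flow}

A particle at height $y$ responds to the mode $k$ of $g$ only at the time frequency
$-kb(y)$. Different heights therefore see orthogonal parts of $g$, and $L_Jg$ does not
grow with $|J|$. The following lemma is a version of this classical velocity averaging
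effect \cite{GLPS} for a slowly varying profile.

\begin{lem}[Resonance bound]
\label{lem:linear}
Let $g$ be $K$-localized and $|J|\le TK^{-3/4}$. Then $h=L_Jg$ belongs to $H^1_0(D)$,
satisfies $h=h_K$, and
\begin{align*}
K\|h\|_2+\|\p_xh\|_2+\frac{1}{1+|J|}\|\p_yh\|_2\lesssim\Lambda\|\nabla g\|_J .
\end{align*}
\end{lem}

\begin{proof}
Let $J=[s,t]$ and $\vartheta(r,y)=\int_s^rb(r',y)\,dr'$. Then
\begin{align*}
\hat h_k(y)=\int_J\hat g_k(r,y)e^{ik\vartheta(r,y)}\,dr .
\end{align*}
Fix $K\le|k|<2K$ and set
\begin{align*}
N_k^2=\int_J\int_Ik^2|\hat g_k|^2+|\p_y\hat g_k|^2\,dy\,dr,\qquad
G(r,y)=\hat g_k(r,y)e^{ik(r-s)b(s,y)} .
\end{align*}
For $r_1\in J$ let $F(\sigma,y)=\int_s^{r_1}\hat g_k(r,y)e^{i\sigma(r-s)}\,dr$. Since
$F(\sigma,\cdot)\in H^1_0(I)$, we have for all $y$ that
\begin{align*}
|F(\sigma,y)|^2\le m(\sigma):=\|F(\sigma,\cdot)\|_{L^2_y}\|\p_yF(\sigma,\cdot)\|_{L^2_y}.
\end{align*}
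By Plancherel's theorem in $\sigma$ it holds that
$\int m\,d\sigma\lesssim|k|^{-1}N_k^2$. Using $\p_yb\ge\frac12$ we obtain
\begin{align*}
\Big\|\int_s^{r_1}G\,dr\Big\|_{L^2_y}^2\le\int_Im(kb(s,y))\,dy
\le\frac2{|k|}\int_\R m\,d\sigma\lesssim k^{-2}N_k^2 ,
\end{align*}
uniformly in $r_1$. An integration by parts in $r$ and Minkowski's inequality now give,
for any amplitude $a(r,y)$,
\begin{align}
\label{eq:amplitude}
\Big\|\int_JGa\,dr\Big\|_{L^2_y}\lesssim
\Big(\|a(t)\|_{L^\infty_y}+\int_J\|\p_ra\|_{L^\infty_y}\,dr\Big)|k|^{-1}N_k .
\end{align}

We have $\hat h_k=\int_JGa_0\,dr$ with $a_0=e^{ik(\vartheta(r,y)-(r-s)b(s,y))}$. By
\eqref{eq:b},
\begin{align*}
\int_J\|\p_ra_0\|_{L^\infty_y}\,dr\le2K\Lambda(|J|/T)^{4/3}\le2\Lambda .
\end{align*}
Hence $|k|\|\hat h_k\|_{L^2_y}\lesssim\Lambda N_k$. Furthermore,
\begin{align*}
\p_y\hat h_k=\int_J\p_y\hat g_k\,e^{ik\vartheta}\,dr+ik\int_JG\,a_0\,\p_y\vartheta\,dr .
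\end{align*}
The first term has norm at most $|J|^{1/2}N_k$. Since
$|\p_y\vartheta|\le\frac32|J|$ and $|\p_r\p_y\vartheta|\le\frac32$, the second has norm
$\lesssim\Lambda|J|N_k$ by \eqref{eq:amplitude}. It remains to sum the squares over $k$.
\end{proof}

\subsection{The Perturbed Flow}

A trapped particle stays in resonance, so that $R_Jg$ can be large at some points. We
therefore measure this remainder in $L^1$, where it can later be paired with the
bounded vorticity.

\begin{prop}[Path estimates]
\label{prop:paths}
Let $J=[s,t]$ and let $Y_t$ be the second component of $\Phi_{s,t}(x,y)$.
\begin{enumerate}
\item If $g$ is $K$-localized and $|J|\le TK^{-3/4}$, then
\begin{align*}
\|R_Jg\|_1\lesssim\Lambda^2|J|\,\E_w(J)^{1/2}\|\nabla g\|_J .
\end{align*}
\item We can write $Y_t-y=p+q$ with
\begin{align*}
\|p\|_2\lesssim\Lambda\E_w(J)^{1/2},\qquad\|q\|_1\lesssim\Lambda^2|J|\,\E_w(J).
\end{align*}
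\item If $\tau\ge\max(1,|J|)$, then
$\|d_\tau(\Phi_{s,t},\Theta_{s,t})\|_2\lesssim\Lambda\tau\,\E_w(J)^{1/2}$.
\end{enumerate}
\end{prop}

The three statements depend on each other, and we close the circle by bisecting $J$.
The bisection is modeled on the sewing lemma \cite{Gu}; compare also the use of
averaged fields along irregular paths in \cite{CG}.

\begin{proof}[Proof of Proposition \ref{prop:paths}]
Let $A\in[0,\infty]$ be the smallest constant such that
\begin{align}
\label{eq:A}
\|R_Jg\|_1\le A|J|\,\E_w(J)^{1/2}\|\nabla g\|_J
\end{align}
holds for all $K$, all $J\subset J_0$ with $|J|\le TK^{-3/4}$ and all $K$-localized $g$.

\underline{Step 1: A rough bound.}
Write $\Phi_{s,r}(x,y)=(X_r,Y_r)$ and $\Theta_{s,r}(x,y)=(X^0_r,y)$, with $X_r,X^0_r$
lifted to $\R$. For $r\in J$ we have
\begin{align}
\label{eq:Y}
Y_r-y&=\int_s^rw^y(r',\Phi_{s,r'})\,dr',\\
\label{eq:X}
|X_r-X^0_r|&\le\frac32\int_J|Y_{r'}-y|\,dr'+W,\qquad
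W:=\int_J|w(r',\Phi_{s,r'})|\,dr' .
\end{align}
Since the flow preserves measure, $\|W\|_2\le|J|^{1/2}\E_w(J)^{1/2}$. As
$|Y_r-y|\le W$, it follows that
\begin{align*}
\|d_1(\Phi_{s,r},\Theta_{s,r})\|_2\lesssim(1+|J|)|J|^{1/2}\E_w(J)^{1/2}.
\end{align*}
We apply \eqref{eq:comp} to $g(r)$, for which
$\|g(r)\|_{1,1}\lesssim\|\nabla g(r)\|_2$, and integrate in $r$. This gives
\begin{align}
\label{eq:short}
\|R_Jg\|_1\lesssim(1+|J|)\,|J|\,\E_w(J)^{1/2}\|\nabla g\|_J .
\end{align}
In particular, $A$ is finite.

\underline{Step 2: The displacement in terms of $A$.}
Let $J=[s,t]\subset J_0$ be arbitrary. The function $w^y_K=\p_x\phi_K$ is $K$-localized
and
\begin{align*}
\|\nabla w^y_K\|_J=\|\p_xw_K\|_J\le2K^{1/2}\E_w(J)^{1/2}.
\end{align*}
Divide $J$ into $N=\lceil K^{3/4}\rceil$ equal intervals $J_j=[s_j,s_{j+1}]$, so that
$|J_j|\le TK^{-3/4}$. Then
\begin{align*}
\int_Jw^y_K(r,\Phi_{s,r})\,dr
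=\underbrace{\sum_j(L_{J_j}w^y_K)\circ\Phi_{s,s_j}}_{=:\,p^{K}}
+\underbrace{\sum_j(R_{J_j}w^y_K)\circ\Phi_{s,s_j}}_{=:\,q^{K}} .
\end{align*}
We use Lemma \ref{lem:linear} for $p^K$ and \eqref{eq:A} for $q^K$. By the
Cauchy--Schwarz inequality in $j$ and the additivity of $\E_w$,
\begin{align*}
\|p^{K}\|_2&\lesssim\Lambda K^{-1}N^{1/2}\|\nabla w^y_K\|_J
\lesssim\Lambda K^{-1/8}\E_w(J)^{1/2},\\
\|q^{K}\|_1&\le A\frac{|J|}{N}\E_w(J)^{1/2}\|\nabla w^y_K\|_J
\lesssim AK^{-1/4}|J|\,\E_w(J).
\end{align*}
Both bounds are summable over dyadic $K$. We apply this to each interval
$[s,r]\subset J$ and obtain from \eqref{eq:Y} that
\begin{align}
\label{eq:pq}
Y_r-y=p_r+q_r,\qquad\|p_r\|_2\lesssim\Lambda\E_w(J)^{1/2},\qquad
\|q_r\|_1\lesssim A|J|\,\E_w(J).
\end{align}
Now let $\tau\ge\max(1,|J|)$. By \eqref{eq:X} we have
$d_\tau(\Phi_{s,t},\Theta_{s,t})\le\min(1,P+Q)$, where
\begin{align*}
P=\tau|p_t|+\frac32\int_J|p_r|\,dr+W,\qquad Q=\tau|q_t|+\frac32\int_J|q_r|\,dr .
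\end{align*}
Here $\|P\|_2\lesssim\Lambda\tau\E_w(J)^{1/2}$ and $\|Q\|_1\lesssim A\tau^2\E_w(J)$.
Since $\min(1,P+Q)^2\le2P^2+2Q$, we conclude that
\begin{align}
\label{eq:dA}
\|d_\tau(\Phi_{s,t},\Theta_{s,t})\|_2\lesssim(\Lambda+A^{1/2})\,\tau\,\E_w(J)^{1/2}.
\end{align}
Note that, owing to the truncation of the distance, only the square root of $A$ appears.

\underline{Step 3: Bisection.}
Let $g$ be $K$-localized and $2\le|J|\le TK^{-3/4}$. Split $J=[s,t]$ at its midpoint
$m$ into $J_1=[s,m]$ and $J_2=[m,t]$. Set $\tau=|J|/2$ and $h=L_{J_2}g$. By the group
property of the two flows,
\begin{align*}
R_Jg=R_{J_1}g+(R_{J_2}g)\circ\Phi_{s,m}+\big(h\circ\Phi_{s,m}-h\circ\Theta_{s,m}\big).
\end{align*}
By \eqref{eq:A} and the Cauchy--Schwarz inequality, the $L^1$ norms of the first two
terms add up to at most
\begin{align*}
A\tau\sum_{j=1}^2\E_w(J_j)^{1/2}\|\nabla g\|_{J_j}
\le\frac A2|J|\,\E_w(J)^{1/2}\|\nabla g\|_J .
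\end{align*}
Lemma \ref{lem:linear} gives $\|h\|_{1,\tau}\lesssim\Lambda\|\nabla g\|_J$. Hence, by
\eqref{eq:comp} and by \eqref{eq:dA} on $J_1$, the last term has $L^1$ norm
\begin{align*}
\lesssim\Lambda(\Lambda+A^{1/2})|J|\,\E_w(J)^{1/2}\|\nabla g\|_J .
\end{align*}
Intervals with $|J|\le2$ are covered by \eqref{eq:short}. By the minimality of $A$,
\begin{align*}
A\le\frac A2+C\Lambda(\Lambda+A^{1/2}).
\end{align*}
Since $A$ is finite, it follows that $A\lesssim\Lambda^2$. This is the first statement,
and the other two are \eqref{eq:pq} and \eqref{eq:dA}.
\end{proof}

\section{Transported Quantities}
\label{sec:transport}

We return to a solution of \eqref{eq:main}. Let $S(t,s)$ be the solution operator of
\eqref{eq:scalar}, and let $S^0(t,s)$ be the solution operator of the same equation
with $u$ replaced by the mean flow $(U,0)$. Both are contractions on every $L^p$, and
$\omega(t)=S(t,s)\omega(s)$.

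\begin{prop}[Comparison with the mean flow]
\label{prop:transport}
Let $T$ be admissible, let $J=[s,t]$ with $|J|\le T$ and let $f\in L^2\cap L^\infty$.
\begin{enumerate}
\item If $g$ is $K$-localized and $|J|\le TK^{-3/4}$, then
\begin{align*}
\Big|\int_J(S(r,s)f,g(r))\,dr\Big|\lesssim
\Big(K^{-1}\|f_K\|_2+|J|\,\|f\|_\infty\E(J)^{1/2}\Big)\|\nabla g\|_J .
\end{align*}
\item If $h\in H^1_0(D)$ and $\tau\ge\max(1,|J|)$, then
\begin{align*}
\big|\big(S(t,s)f-S^0(t,s)f,h\big)\big|\lesssim
\tau\|f\|_\infty\E(J)^{1/2}\|h\|_{1,\tau}.
\end{align*}
\item If $f$ is Lipschitz and depends only on $y$, then
\begin{align*}
\|S(t,s)f-S^0(t,s)f\|_2\lesssim\big(T\|f\|_\infty+\|f'\|_\infty\big)\E(J)^{1/2}.
\end{align*}
\end{enumerate}
\end{prop}

\begin{proof}
Let $B=(B^1,B^2)$ be a planar Brownian motion with $B_s=0$, and let $Z_r(z)$ solve
\begin{align*}
dZ_r=\big((Z_r^y,0)+u(r,Z_r)\big)\,dr+\sqrt{2\nu}\,dB_r,\qquad Z_s=z .
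\end{align*}
Since the drift is divergence free, \eqref{eq:scalar} is the forward Kolmogorov
equation of this process. Thus $(S(r,s)f,h)=\mathbb{E}(f,h\circ Z_r)$.

The noise is the same for all particles and can be removed by a translation. Set
\begin{align*}
\beta_r=\sqrt{2\nu}B^2_r,\qquad\alpha_r=\sqrt{2\nu}B^1_r+\int_s^r\beta_{r'}\,dr',\qquad
\sigma_r(x,y)=(x+\alpha_r,y+\beta_r).
\end{align*}
Then $Z_r=\sigma_r\circ\Phi_{s,r}$, where $\Phi$ is the flow of Section
\ref{sec:paths} for
\begin{align*}
b(r,y)=y+U(r,y+\beta_r),\qquad w(r)=u_{\neq}(r)\circ\sigma_r .
\end{align*}
The same argument applies to $S^0$, and we obtain
\begin{align}
\label{eq:rep}
\begin{split}
(S(r,s)f,h)&=\mathbb{E}(f,h\circ\sigma_r\circ\Phi_{s,r}),\\
(S^0(r,s)f,h)&=\mathbb{E}(f,h\circ\sigma_r\circ\Theta_{s,r}).
\end{split}
\end{align}
If $\nu=0$, and in particular in the finite channel, $\sigma_r$ is the identity.

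Translations commute with the projections in $x$ and preserve all norms that we use, so
$\E_w=\E$. By Lemma \ref{lem:mean}, condition \eqref{eq:b} holds on $J_0=J$ with
\begin{align*}
\Lambda=1+\epsilon T^{4/3}[\beta]_{C^{1/3}(J)} .
\end{align*}
By Brownian scaling, $[\beta]_{C^{1/3}(J)}$ has the law of $\sqrt{2\nu}|J|^{1/6}$ times
the $C^{1/3}$ seminorm of a standard Brownian motion on $[0,1]$, which has finite
moments. Since $\epsilon T^{3/2}\sqrt{2\nu}\le1$, it follows that
$\mathbb{E}\Lambda^2\lesssim1$. We may therefore apply the results of Section
\ref{sec:paths} for each realization and then take expectations.

\underline{Ad 1:} Let $\tilde g(r)=g(r)\circ\sigma_r$. By \eqref{eq:rep} the integral
equals $\mathbb{E}\big[(f_K,L_J\tilde g)+(f,R_J\tilde g)\big]$. We use Lemma
\ref{lem:linear} for the first term and Proposition \ref{prop:paths}(1) for the second.

\underline{Ad 2:} This follows from \eqref{eq:rep}, from \eqref{eq:comp} applied to
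$h\circ\sigma_t$ and from Proposition \ref{prop:paths}(3).

\underline{Ad 3:} Here $f\circ\Theta_{s,t}=f$. Hence, for $h\in L^2$,
\begin{align*}
\big(S(t,s)f-S^0(t,s)f,h\big)=\mathbb{E}\big(f-f\circ\Phi_{s,t},\,
h\circ\sigma_t\circ\Phi_{s,t}\big).
\end{align*}
We have
$|f-f\circ\Phi_{s,t}|\le(2\|f\|_\infty+T^{-1}\|f'\|_\infty)\,d_T(\Phi_{s,t},\Theta_{s,t})$
and conclude by Proposition \ref{prop:paths}(3).
\end{proof}

\section{Inviscid Damping and Enhanced Dissipation}
\label{sec:full}

\subsection{The Damping Estimate}

We now test the vorticity against its own stream function. The following estimate holds
on arbitrarily long intervals and for all $\nu\ge0$.

\begin{prop}[Damping]
\label{prop:damping}
There is an absolute constant $c_0\in(0,\frac14]$ such that if $T$ is admissible and
$\epsilon T\le c_0$, then for every interval $J=[t_0,t_1]$,
\begin{align*}
\E(J)\lesssim\|\omega_{\neq}(t_0)\|_2^2+\frac1T\|\omega_{\neq}\|_J^2 .
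\end{align*}
\end{prop}

\begin{proof}
Fix $K$, let $\tau=TK^{-3/4}$ and for $s\in J$ let $J_s=[s,s+\tau]\cap J$. We have
\begin{align*}
\|u_K\|_{J_s}^2=-\int_{J_s}(S(r,s)\omega(s),\psi_K(r))\,dr,\qquad
\|\nabla\psi_K\|_{J_s}=\|u_K\|_{J_s}.
\end{align*}
Proposition \ref{prop:transport}(1) thus yields
\begin{align}
\label{eq:local}
K\|u_K\|_{J_s}^2\lesssim K^{-1}\|\omega_K(s)\|_2^2+K^{-1/2}(\epsilon T)^2\E(J_s).
\end{align}
For every function $F\ge0$ on $J$, Fubini's theorem shows that
\begin{align*}
\int_JF\le\int_{J_{t_0}}F+\frac1\tau\int_J\Big(\int_{J_s}F\Big)\,ds\le2\int_JF .
\end{align*}
We hence add \eqref{eq:local} for $s=t_0$ to $\tau^{-1}$ times its integral over
$s\in J$ and obtain
\begin{align*}
K\|u_K\|_J^2\lesssim K^{-1}\|\omega_K(t_0)\|_2^2+\frac{K^{-1/4}}{T}\|\omega_K\|_J^2
+K^{-1/2}(\epsilon T)^2\E(J).
\end{align*}
We sum over $K$. Since $\E(J)$ is finite by \eqref{eq:rough}, the last term can be
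absorbed if $c_0$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:euler}]
If $\epsilon>c_0$, then \eqref{eq:euler} follows from \eqref{eq:rough}. Otherwise
$T=c_0/\epsilon$ is admissible, and \eqref{eq:euler} follows from Proposition
\ref{prop:damping} and the conservation of $\|\omega\|_2$.

Let now $D=\T\times[0,1]$, so that $\|\omega_0\|_2\lesssim\epsilon$. For
$\epsilon>c_0$ the bound \eqref{eq:height} is trivial. Otherwise
$\E(J)\lesssim\epsilon^2$ on each interval with $|J|\le T$. By Lemma \ref{lem:mean} we
can apply Proposition \ref{prop:paths}(2) with $b=y+U$, $w=u_{\neq}$ and $\Lambda=1$.
As $D$ has finite measure, the change of height during $J$ has $L^1$ norm
$\lesssim\epsilon+T\epsilon^2\lesssim\epsilon$. The flow preserves measure, so adding
up at most $1+t/T$ such intervals gives \eqref{eq:height}.

Finally, let $\varphi\in L^\infty(0,1)$ and $F(y)=\int_0^y\varphi$. By \eqref{eq:U},
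\begin{align*}
2\pi\int_0^1(U(t)-U(0))\varphi\,dy=\int_0^t\int_Du^y\omega F'
=\int_D\omega_0\,\big(F(Y_t)-F(y)\big).
\end{align*}
Hence $\|U(t)-U(0)\|_1\lesssim\epsilon(\epsilon+\epsilon^2t)$. Since
$|U|\le\epsilon$, we obtain $\|U(t)-U(0)\|_2^2\lesssim\epsilon^3+\epsilon^4t$. Together
with \eqref{eq:euler} this proves \eqref{eq:frozen}.
\end{proof}

\subsection{Viscous Flows of Arbitrary Amplitude}

For the rest of this section let $D=\T\times\R$. The next proposition expresses that the
non-shear part of a transported quantity cannot remain at vertical scales much larger than
$1/T$. It is a quantitative instance of the principle that mixing forces dissipation
\cite{CKRZ}.

\begin{prop}[Mixing]
\label{prop:mixing}
Let $\nu>0$ and let $T$ be admissible. Let $f$ solve \eqref{eq:scalar} on
$J=[t_0,t_1]$ with $f(t_0)\in L^2$ and $|f(t_0)|\le3\epsilon$. Then
\begin{align*}
\frac1T\|f_{\neq}\|_J^2+\frac1{T^3}\|\nabla f\|_J^2\lesssim
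\frac{1}{\nu T^3}\|f(t_0)\|_2^2+(\epsilon T)^2\E(J).
\end{align*}
\end{prop}

\begin{proof}
By \eqref{eq:energy} and since $\nu T^3\le1$, it suffices to show for each $K$ that
\begin{align}
\label{eq:mixK}
\frac1T\|f_K\|_J^2\lesssim\frac1{T^3}\|\nabla f_K\|_J^2
+\frac1K\Big(\|f(t_0)\|_2^2+(\epsilon T)^2\E(J)\Big).
\end{align}
For $K>T$ this holds because $\|f_K\|_2\le T^{-1}\|\p_xf_K\|_2$. So let $K\le T$ and
$\tau=T/K\in[1,T]$, and consider $s$ and $t=s+\tau$ in $J$. Let $h$ be the projection
of $f_K(t)$ onto vertical frequencies $|\eta|\le T/8$. Then
\begin{align*}
\|f_K(t)-h\|_2\le8T^{-1}\|\p_yf_K(t)\|_2,\qquad\|h\|_{1,\tau}\le4K\|h\|_2 .
\end{align*}
Since $\|h\|_2^2=(S(t,s)f(s),h)$, Proposition \ref{prop:transport}(2) and
\eqref{eq:rep} give
\begin{align*}
\|h\|_2^2\le\mathbb{E}|(f_K(s),G)|+C\epsilon T\,\E([s,t])^{1/2}\|h\|_2,\qquad
G=h\circ\sigma_t\circ\Theta_{s,t}.
\end{align*}
Here $\Theta_{s,t}(x,y)=(x+\vartheta(y),y)$ with $|\vartheta'-\tau|\le\tau/4$. By the
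chain rule,
\begin{align*}
\tau\p_xG=\p_yG-(\p_yh)\circ\sigma_t\circ\Theta_{s,t}-(\vartheta'-\tau)\p_xG .
\end{align*}
We pair this identity with $\p_x^{-1}f_K(s)$ and integrate by parts. Using $K\tau=T$
and $\|\p_yh\|_2\le\frac T8\|h\|_2$, we obtain
\begin{align*}
|(f_K(s),G)|\le\Big(T^{-1}\|\p_yf_K(s)\|_2+\big(\tfrac18+\tfrac14\big)\|f_K(s)\|_2\Big)\|h\|_2 .
\end{align*}
Altogether,
\begin{align*}
\|f_K(s+\tau)\|_2\le\tfrac38\|f_K(s)\|_2
&+\frac8T\Big(\|\p_yf_K(s)\|_2+\|\p_yf_K(s+\tau)\|_2\Big)\\
&+C\epsilon T\,\E([s,s+\tau])^{1/2}.
\end{align*}
We take the $L^2$ norm over $s\in[t_0,t_1-\tau]$, and for times in $[t_0,t_0+\tau]$ we
use that $\|f_K\|_2\le\|f(t_0)\|_2$. This gives
\begin{align*}
\|f_K\|_J\le\tau^{1/2}\|f(t_0)\|_2+\tfrac38\|f_K\|_J+\frac{16}T\|\p_yf_K\|_J
+C\epsilon T\tau^{1/2}\E(J)^{1/2},
\end{align*}
which implies \eqref{eq:mixK}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:ns1} and \eqref{eq:ns2}]
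Let $J=[0,t]$ and let $c_1\le c_0$ be a small absolute constant. If $\epsilon>c_1$,
both estimates follow from \eqref{eq:rough}, \eqref{eq:energy} and
$\|\omega_{\neq}\|_2\le\|\p_x\omega\|_2$. Otherwise $T=\min(c_1/\epsilon,\nu^{-1/3})$
is admissible. Propositions \ref{prop:damping} and \ref{prop:mixing} with $f=\omega$
give
\begin{align*}
\E(J)+\frac1T\|\omega_{\neq}\|_J^2\lesssim\frac1{\nu T^3}\|\omega_0\|_2^2+c_1^2\E(J),
\end{align*}
and we fix $c_1$ such that the last term can be absorbed. Since
\begin{align*}
\frac1{\nu T^3}\lesssim1+\frac{\epsilon^3}\nu,\qquad
\frac1{\nu T^2}\lesssim\nu^{-1/3}+\frac{\epsilon^2}\nu,
\end{align*}
this proves \eqref{eq:ns2} and $\E(J)\lesssim(1+\epsilon^3/\nu)\|\omega_0\|_2^2$. If
$T=\nu^{-1/3}$, then $\epsilon^3/\nu\le1$ and \eqref{eq:ns1} follows. If
$T=c_1/\epsilon$, the remaining bound $\E(J)\lesssim(1+\epsilon t)\|\omega_0\|_2^2$ is
given by Proposition \ref{prop:damping}.
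\end{proof}

\subsection{The Stability Threshold}

Let $T=\nu^{-1/3}$. The quantity $\|\omega_{\neq}\|_2$ is not well suited for an
iteration, since a rough mean vorticity can feed the non-zero modes. We instead measure
the distance to the following set of shear profiles:
\begin{align*}
\mathcal S=\big\{\varphi\in L^2(\R):\ |\varphi|\le2\epsilon,\ |\varphi'|\le2\epsilon T\big\}.
\end{align*}

\begin{lem}[Contraction]
\label{lem:contraction}
There are an absolute integer $N$ and an absolute constant $c_2>0$ such that the
following holds if $\epsilon T\le c_2$. Let $t_0\ge0$, $\varphi\in\mathcal S$,
$E=\|\omega(t_0)-\varphi\|_2$ and $J=[t_0,t_0+2NT]$. Then
$\|\omega_{\neq}(t)\|_2\le2E$ for $t\in J$. Furthermore, there are
$t_*\in[t_0+NT,t_0+2NT]$ and $\varphi_*\in\mathcal S$ with
$\|\omega(t_*)-\varphi_*\|_2\le E/2$.
\end{lem}

\begin{proof}
All implicit constants below are independent of $N$. We write
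$\omega=\bar\varphi+f+e$, where
\begin{align*}
\bar\varphi(t)&=S^0(t,t_0)\varphi=e^{\nu(t-t_0)\p_y^2}\varphi\in\mathcal S,\\
f(t)&=S(t,t_0)(\omega(t_0)-\varphi),\qquad e(t)=S(t,t_0)\varphi-S^0(t,t_0)\varphi .
\end{align*}
For $t\in J$ choose $t_0=s_0\le\dots\le s_{2N}=t$ with $s_{j+1}-s_j\le T$. Then
\begin{align*}
e(t)=\sum_jS(t,s_{j+1})\big(S(s_{j+1},s_j)-S^0(s_{j+1},s_j)\big)\bar\varphi(s_j),
\end{align*}
so Proposition \ref{prop:transport}(3) gives
$\|e(t)\|_2\lesssim N^{1/2}\epsilon T\,\E(J)^{1/2}$. We have
$\omega_{\neq}=f_{\neq}+e_{\neq}$, $|f(t_0)|\le3\epsilon$ and
$\|\omega_{\neq}(t_0)\|_2\le E$. Propositions \ref{prop:damping} and
\ref{prop:mixing} hence show that
\begin{align*}
\E(J)\lesssim E^2+\frac1T\|f_{\neq}\|_J^2+\frac1T\|e\|_J^2
\lesssim E^2+(N\epsilon T)^2\E(J).
\end{align*}
If $Nc_2$ is small enough, it follows that $\E(J)\lesssim E^2$ and
\begin{align*}
\|e(t)\|_2\le CN^{1/2}c_2E\le E .
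\end{align*}
As $\|f(t)\|_2\le E$, this proves the first claim.

By Proposition \ref{prop:mixing} we now have
$T^{-1}\|f_{\neq}\|_J^2+T^{-3}\|\p_yf\|_J^2\lesssim E^2$. Thus there is
$t_*\in[t_0+NT,t_0+2NT]$ with
\begin{align*}
\|f_{\neq}(t_*)\|_2+T^{-1}\|\p_yf(t_*)\|_2\lesssim N^{-1/2}E .
\end{align*}
Let $\Pi g(y)$ be the average of $g$ over $\T\times[y-T^{-1},y+T^{-1}]$ and set
\begin{align*}
\varphi_*=\Pi\omega(t_*)+(1-\Pi)\bar\varphi(t_*).
\end{align*}
We have $|\Pi\omega|\le\epsilon$ and $|\p_y\Pi\omega|\le\epsilon T$. Since
$\nu(t_*-t_0)\ge NT^{-2}$, the heat kernel gives
$|\p_y\bar\varphi(t_*)|\le2\epsilon T(\pi N)^{-1/2}\le\epsilon T/2$ for $N\ge6$. Hence
$(1-\Pi)\bar\varphi(t_*)$ is bounded by $\epsilon/2$ and its derivative is bounded by
$\epsilon T$. Thus $\varphi_*\in\mathcal S$. Finally,
$\omega(t_*)-\varphi_*=(1-\Pi)(f+e)(t_*)$ and therefore
\begin{align*}
\|\omega(t_*)-\varphi_*\|_2
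&\le\|f_{\neq}(t_*)\|_2+T^{-1}\|\p_yf(t_*)\|_2+2\|e(t_*)\|_2\\
&\lesssim\big(N^{-1/2}+N^{1/2}c_2\big)E .
\end{align*}
We first choose $N$ large and then $c_2\le c_0$ small.
\end{proof}

\begin{proof}[Proof of \eqref{eq:ns3}]
We iterate Lemma \ref{lem:contraction}, starting from $t_0=0$ and $\varphi=0$. This
yields times $t_n$ with $NT\le t_{n+1}-t_n\le2NT$ such that
$\|\omega_{\neq}(t)\|_2\le2^{1-n}\|\omega_0\|_2$ on $[t_n,t_{n+1}]$. On this interval
$n+1\ge t/(2NT)$, so that
$\|\omega_{\neq}(t)\|_2\le4\cdot2^{-t/(2NT)}\|\omega_0\|_2$. This completes the proof
of Theorem \ref{thm:ns}.
\end{proof}

\subsection{Trapped Vortices}

It remains to show optimality. That the energy can prevent convergence to a shear flow
is a known idea, see \cite{DD,GL2}. We apply it to a vortex whose amplitude and width
are both of order $\epsilon$, and we keep track of the viscous loss.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
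Fix $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le\chi(0)=1$ and $\int\chi=1$. Let
$\delta=\epsilon/100$ and
\begin{align*}
\omega_0=-\frac\epsilon2(1+\cos x)\,\chi(y/\delta).
\end{align*}
The bounds on the norms of $\omega_0$ follow by scaling. The function $\rho=-\omega$
satisfies $0\le\rho\le\epsilon$ and $\|\rho\|_1=\pi\epsilon\delta$ for all times. Let
$\psi_0=\frac12|y|*\langle\omega\rangle$ and $\Psi=-\frac{y^2}2+\psi_0+\psi$. Then
$\nabla^\perp\Psi$ is the full velocity and $\Delta\Psi=\omega-1$. We consider the energy
\begin{align*}
H&=\int_D(-y^2+\psi_0+\psi)\,\omega\\
&=\int_Dy^2\rho+\pi\iint|y-y'|\langle\rho\rangle(y)\langle\rho\rangle(y')\,dy\,dy'
-\|u_{\neq}\|_2^2 .
\end{align*}
The transport term does not contribute to its derivative, so that
\begin{align*}
\frac{dH}{dt}=2\int_D\Psi\,\dt\omega=2\nu\int_D(\omega-1)\omega
\le4\nu\|\rho\|_1=4\pi\nu\epsilon\delta .
\end{align*}
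At time $0$ the first two terms of $H$ are at most $\pi\epsilon\delta^3$ and
$\frac\pi2\epsilon^2\delta^3$, while
\begin{align*}
\|u_{\neq}(0)\|_2^2=\frac{\pi\epsilon^2}8\iint e^{-|y-y'|}\chi(y/\delta)\chi(y'/\delta)\,dy\,dy'
\ge\frac\pi8e^{-2\delta}\epsilon^2\delta^2 .
\end{align*}
Hence $H(0)\le-\frac\pi{10}\epsilon^2\delta^2$, and
$H(t)\le-\frac\pi{20}\epsilon^2\delta^2$ as long as $\nu t\le\epsilon\delta/80$. For
these times,
\begin{align}
\label{eq:trapped}
\|u_{\neq}\|_2^2\ge\frac\pi{20}\epsilon^2\delta^2+\int_Dy^2\rho .
\end{align}
Since $\|\omega_0\|_2^2\le\pi\epsilon^2\delta$, this proves the first lower bound.

For the second one, note that $\|u_{\neq}\|_2^2=-(\omega_{\neq},\psi)$ and
$\sup_y\|\psi(\cdot,y)\|_{L^2_x}\le\|\nabla\psi\|_2$. Splitting the integral at
$|y|=8\epsilon$ and using $\rho^2\le\epsilon\rho$, we obtain
\begin{align*}
\|u_{\neq}\|_2\le\int_\R\|\omega_{\neq}(\cdot,y)\|_{L^2_x}\,dy
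\le4\epsilon^{1/2}\|\omega_{\neq}\|_2+\frac12\Big(\int_Dy^2\rho\Big)^{1/2}.
\end{align*}
By \eqref{eq:trapped} the last term is at most $\frac12\|u_{\neq}\|_2$. Thus
$\|\omega_{\neq}\|_2\ge\frac18\epsilon^{-1/2}\|u_{\neq}\|_2\ge c\|\omega_0\|_2$.
\end{proof}

\section{Discussion}
\label{sec:discussion}

The results above separate what echo chains can do to the vorticity from what they can
do to the velocity. We close with some comments on their scope:
\begin{itemize}
\item The time integral in Theorem \ref{thm:euler} cannot be replaced by a pointwise
bound. Indeed, we may prescribe $\omega=\epsilon\cos(x)\chi(y)$ at any late time and
solve the Euler equations backwards. This yields data with the same $L^p$ norms for
which $\|u_{\neq}\|_2$ is comparable to $\|\omega_0\|_2$ at that time. The theorem
shows that such events occupy a fraction $O(\epsilon)$ of any interval of length
$1/\epsilon$.
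\item The vortices of Theorem \ref{thm:sharp} are small in $H^s$ only for $s<3/2$.
Whether smoother small data can create a permanent vortex remains open. By Proposition
\ref{prop:damping}, any structure which persists must satisfy
$\|u_{\neq}\|_2^2\lesssim\epsilon\|\omega_{\neq}\|_2^2$ on average in time.
\item For $\epsilon\gg\nu^{1/3}$ we obtain the sharp time scale in the integrated form
\eqref{eq:ns2}. We do not claim exponential decay at the rate $\nu/\epsilon^2$.
\item Section \ref{sec:paths} allows for curved shear profiles. Couette flow enters
through its constant vorticity, which makes $\|\omega\|_{L^\infty}$ non-increasing. An
extension to general monotone shear flows would need a substitute for this bound.
\end{itemize}

\appendix
\section{A Pointwise Inequality and a Proof of \texorpdfstring{\eqref{eq:comp}}{the Composition Estimate}}
\label{sec:appendix}

Let $M$ be the Hardy--Littlewood maximal operator restricted to balls of radius at most
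$2$. We use the following classical fact, see \cite{Ha} and \cite[Appendix A]{CDL}: for
$h\in H^1_{\mathrm{loc}}(\R^2)$ there is a null set outside of which
\begin{align*}
|h(z)-h(z')|\le C|z-z'|\big(M|\nabla h|(z)+M|\nabla h|(z')\big)
\qquad\text{whenever }|z-z'|\le1 .
\end{align*}
The operator $M$ is bounded on $L^2(\T\times\R)$.

\begin{proof}[Proof of \eqref{eq:comp}]
We extend $h$ by zero to $\T\times\R$. We claim that there is a function $\mathcal H$
with $\|\mathcal H\|_2\lesssim\|h\|_{1,\tau}$ such that, outside a null set,
\begin{align*}
|h(z)-h(z')|\le d_\tau(z,z')\big(\mathcal H(z)+\mathcal H(z')\big).
\end{align*}
The change of variables $y\mapsto\tau y$ multiplies all $L^2$ norms by the same factor
and reduces the claim to $\tau=1$. In that case we take
$\mathcal H=|h|+CM|\nabla h|$, using the above inequality if $d_1(z,z')<1$ and the
triangle inequality otherwise. Since $\Phi$ and $\Theta$ preserve measure, we may insert
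$z=\Phi(\cdot)$ and $z'=\Theta(\cdot)$ and integrate. The result follows by the
Cauchy--Schwarz inequality.
\end{proof}

\end{document}
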